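\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=20mm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{rmk}[teo]{Remark}

\title{$L_p$ functional Busemann--Petty centroid inequality for $0<p<1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For $p\ge1$, the $L_p$ Busemann--Petty centroid inequality has a sharp functional form, due to Haddad, Jim\'enez and Silva. We extend both inequalities to exponents $p<1$, where the moment function need not be convex. In $\R^n$ they hold, with ellipsoidal extremals, for all $p>p_n$, where $p_n<1$ and $p_n\le(\log 2n)^C/n$. They fail for $p<c/n$, so the threshold is optimal up to the logarithmic factor.

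\medskip\noindent\textbf{Keywords.} Centroid body, Moment body, Wulff shape, Gaussian mixture
\end{abstract}

\section{Introduction}

Since Zhang's work \cite{Z}, affine isoperimetric inequalities have been a steady source of sharp inequalities for functions. A central example is the Busemann--Petty centroid inequality \cite{Pe}, with its $L_p$ extension by Lutwak, Yang and Zhang \cite{LYZ}; see \cite{CG,HS,PP} for other proofs and generalizations, and \cite{HJM} for applications of Sobolev type. Haddad, Jim\'enez and Silva \cite[Theorem 1.1]{HJS} turned it into a mixed volume inequality for a pair of functions.

These results assume $p\ge1$ and depend on the convexity of $|t|^p$. For $p<1$ the dual centroid bodies have been studied in \cite{GG,YY,Be}, and Adamczak, Paouris, Pivovarov and Simanjuntak \cite{APPS} proved the corresponding inequality of Blaschke--Santal\'o type for all $0<p<1$. The centroid inequality is stronger than that one, and to our knowledge it has not been established for any $p<1$.

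We show that the inequality of \cite{HJS} continues below $p=1$ in every dimension, and that it breaks down at $p=n^{-1+o(1)}$. For $1\le r<n$ and $\lambda\in(\frac n{n+p},1)\cup(1,\infty)$, put $r^*=\frac{nr}{n-r}$ and
\[
\mathcal N(g)=\|g\|_1^{\frac1p+\frac{\lambda}{n(\lambda-1)}}\|g\|_\lambda^{-\frac\lambda{n(\lambda-1)}},\qquad
G_{p,\lambda}(t)=\begin{cases}(1+t^p)^{\frac1{\lambda-1}},&\lambda<1,\\ (1-t^p)_+^{\frac1{\lambda-1}},&\lambda>1.\end{cases}
\]
Let $g_0(y)=G_{p,\lambda}(|y|)$, let $S_{n,r}$ be the best constant in $\|\nabla f\|_r\ge S_{n,r}\|f\|_{r^*}$, and set
\[
C_{n,p,r,\lambda}=S_{n,r}^r\,\mathcal N(g_0)^{-r}\Big(\int_{\R^n} g_0(y)|y_1|^pdy\Big)^{r/p}.
\]
For $r>1$ let $F_r(t)=(1+t^{r/(r-1)})^{1-n/r}$. We write $\gamma$ for Euler's constant.

\begin{teo}\label{main}
There are an absolute constant $C$ and, for each $n\ge2$, a number $p_n<1$ with $p_n\le(\log2n)^C/n$, such that the following holds.

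\emph{(i)} Let $p_n<p<1$ and let $r,\lambda$ be as above. Let $f\in L^{r^*}(\R^n)$ have weak gradient in $L^r$, and let $g\ge0$ be nonzero, with $(1+|y|^p)g$ and $g^\lambda$ integrable. Then
\begin{equation}\label{ineq}
\int_{\R^n}\Big(\int_{\R^n}g(y)|\ip{\nabla f(x)}y|^pdy\Big)^{r/p}dx\ \ge\ C_{n,p,r,\lambda}\,\mathcal N(g)^r\,\|f\|_{r^*}^r .
\end{equation}
The constant is sharp. For $r>1$, equality holds exactly when, almost everywhere,
\[
g(y)=aG_{p,\lambda}(|Ty|),\qquad f(x)=bF_r(t|T(x-x_0)|)
\]
with $a,t>0$, $b\in\R$, $x_0\in\R^n$ and $T\in GL_n(\R)$.

\emph{(ii)} If $0<p<\frac{\pi e^{-\gamma}}n(2e^\gamma n^2)^{-\frac1{n-1}}$, then \eqref{ineq} is false for every $r$ and $\lambda$.
\end{teo}

In particular, one interval $(p_0,1)$ works in all dimensions, and each $p>0$ works in all sufficiently high dimensions.

\section{Notation and tools from Convex Geometry}

From now on $0<p<1$, and $c,C$ are positive absolute constants that may change from line to line. We abbreviate $y_u=\ip yu$. The Euclidean and Hilbert--Schmidt norms are $|\cdot|$, the operator norm is $\|\cdot\|$, and $\omega_n$ is the volume of the unit ball $B_2^n$. The support function and gauge of $W$ are $h_W$ and $\|\cdot\|_W$.

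For a nonzero $g\ge0$ with finite $p$-th moment, define
\[
h_g(u)=\Big(\int g(y)|y_u|^pdy\Big)^{1/p},\qquad M_pg=\{x:\ x_u\le h_g(u)\text{ for all }u\}.
\]
Thus the moment body $M_pg$ is the Wulff shape of $h_g$, and $h_{M_pg}\le h_g$. When $h_g$ is convex this is the usual definition. A \emph{star set} $K$ is given by a measurable radial function $\rho_K\geq0$ with $0<\int_{S^{n-1}}\rho_K^{n+p}<\infty$. Its centroid body is $\Gamma_pK=(c_{n,p}\vol K)^{-1/p}M_p1_K$, normalized by $\Gamma_pB_2^n=B_2^n$.

For an origin-symmetric convex body $W$, the anisotropic Sobolev inequality \cite{CNV} reads
\begin{equation}\label{sob}
\int h_W(\nabla f)^rdx\ge S_{n,r}^r(\vol W/\omega_n)^{r/n}\|f\|_{r^*}^r .
\end{equation}
It is sharp already among functions of $\|x\|_W$. For $r>1$ its extremals are exactly the functions $bF_r(t\|x-x_0\|_W)$. As in \cite{HJS}, we obtain \eqref{ineq} from \eqref{sob} and a volume bound.

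\begin{teo}\label{geo}
If $p_n<p<1$, then $\vol(\Gamma_pK)\ge\vol(K)$ for every star set $K\subset\R^n$. Equality holds if and only if $K$ is an origin-symmetric ellipsoid, up to a null set.
\end{teo}

It is convenient to work with the entropy $H(g)=-\int g\log g$ of a probability density. We also write $H(Y)$ if $Y$ has density $g$. For the density $g_K$ proportional to $e^{-\|y\|_K^p}$, polar coordinates give
\begin{equation}\label{link}
\frac{e^{H(g_K)}}{\vol(M_pg_K)}=b_n\frac{\vol(K)}{\vol(\Gamma_pK)},\qquad b_n=\varsigma(n/p)\,a_n^n,
\end{equation}
where $\varsigma(t)=\Gamma(1+t)(e/t)^t$ and $a_n^{-p}$ is the mean of $|\theta_1|^p$ on $S^{n-1}$. Call $g_K$ \emph{ellipsoidal} if $K$ is an origin-symmetric ellipsoid. By \eqref{link}, Theorem \ref{geo} is contained in the next statement.

\begin{teo}\label{ent}
If $p_n<p<1$, then $e^{H(g)}\le b_n\vol(M_pg)$ for every probability density $g$ on $\R^n$ with finite $p$-th moment. Equality holds if and only if $g$ is ellipsoidal.
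\end{teo}

The function $\varsigma$ is increasing, and $\varsigma(t)/\sqrt{2\pi t}$ decreases to $1$. For a standard Gaussian vector $\xi$ we have $a_n^p=\E|\xi|^p/\gamma_p$, where $\gamma_p=\E|\xi_1|^p$ satisfies $(2e^\gamma)^{-1/2}\le\gamma_p^{1/p}\le1$. So $a_n$ increases with $n$, and $\sqrt n\le a_n\le\sqrt{2e^\gamma n}$. Hence, for $1\le d\le n$,
\begin{equation}\label{bn}
\sqrt{2\pi/p}\le b_1\le e/\sqrt p,\qquad n^{(n-d)/2}b_d\le b_n,\qquad n^{n/2}\le b_n\le\sqrt n\,b_1(2e^\gamma n)^{n/2}.
\end{equation}

Let $W$ be an origin-symmetric convex body with outer unit normal $\nu$. On $\partial W$ we put
\begin{equation}\label{cone}
dm=\frac{\ip x{\nu(x)}}{\vol W}\,d\mathcal H^{n-1}(x),\qquad z=\frac{\nu(x)}{\ip x{\nu(x)}},\qquad\text{so that}\qquad \ip xz=1,\quad\int z\otimes x\,dm=I .
\end{equation}
Then $\bar m=m/n$ is the cone probability measure. We also regard $m$ as a measure in the variable $z$. Suppose that the uniform distribution on $W$ has covariance $I/n$. Then $\int x\otimes x\,dm=(1+\frac2n)I$. Moreover, for unit vectors $u$, subspaces $E$ with orthogonal projection $P_E$, and $q\ge1$,
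\begin{gather}
c\sqrt n\le\frac{\vol_{n-1}(W\cap u^\perp)}{\vol W}\le C\sqrt n,\qquad \int|z_u|\,dm\ge c\sqrt n,\label{hens}\\
\Big(\int|P_Ex|^qd\bar m\Big)^{1/q}\le C\,\frac{\sqrt{\dim E}+q}{\sqrt n}.\label{pao}
\end{gather}
These are Hensley's theorem, its consequence through Cauchy's projection formula, and Paouris' inequality \cite{Pa}; see \cite{BGVV}. The last one passes from $W$ to $\partial W$ by Jensen's inequality in the radial variable.

Our proof studies a maximizer of $e^{H(g)}/\vol(M_pg)$, which turns out to be a mixture of Gaussians. Such mixtures were used for sections of $\ell_p$ balls in \cite{ENT,NT} and for dual centroid bodies in \cite{APPS}. The use of the FKG inequality for a mixing measure of this kind appears in Sellke's work on random surfaces \cite{Se}. Lemma \ref{fkg}(b) is a vector-valued relative of Newman's covariance inequality \cite{Ne}, and Lemma \ref{median} is a log-concavity statement of the type proved in \cite{NT}.

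Section 3 describes the maximizers and their Gaussian structure. Section 4 shows that they are ellipsoidal, first for large $n$ and then for $p$ near $1$, and deduces Theorem \ref{main}.

\section{Preliminary results}

Let $Q_n$ be the supremum of $e^{H(g)}/\vol(M_pg)$ over probability densities on $\R^n$ with finite $p$-th moment. For a finite measure $m$ with compact support, put $\psi_m(y)=\frac1p\int|y_z|^pdm(z)$. If the support spans $\R^n$, let $g_m$ be the density proportional to $e^{-\psi_m}$. Homogeneity gives $\int g_m\psi_m=n/p$, and Jensen's inequality gives
\begin{equation}\label{gibbs}
H(g)\le\int g\psi_m+\log\int e^{-\psi_m},\qquad\text{with equality exactly for }g=g_m .
\end{equation}
In particular $Q_1=b_1$.

\begin{lem}\label{max}
\emph{(a)} Every compact set $Z$ spanning $\R^n$ carries a measure $m$ of mass $n$ with $h_{g_m}\le1$ on $Z$.

\emph{(b)} The supremum $Q_n$ is attained. If $g$ is a maximizer and $m$ is given by \eqref{cone} for $W=M_pg$, then $g=g_m$ and $h_g(z)=1$ for $m$-almost every $z$.
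\end{lem}

\begin{proof}
(a) Let $m$ minimize the lower semicontinuous functional $\log\int e^{-\psi_m}$ among measures of mass $n$ on $Z$. Its derivative towards $n\delta_z$ is $\frac np(1-h_{g_m}(z)^p)$, and this must be nonnegative.

(b) Given any $g$, apply (a) to $Z=\{h_g\le1\}$, obtaining $m'$. Then $M_pg_{m'}\subset M_pg$. By \eqref{gibbs}, $H(g)<H(g_{m'})$ unless $g=g_{m'}$. So it suffices to consider the densities $g_{m'}$, and by homogeneity $m'$ can be moved to the sphere. Our quotient is $GL_n$-invariant. After minimizing $\int|Tz|^pdm'$ over $T\in SL_n$ and dilating (Lewis' position), we may assume $\int_{S^{n-1}}z\otimes z\,dm'=I$. These measures form a compact set on which $\psi_{m'}(y)\ge|y|^p/p$, so the quotient is continuous and attains its maximum. Also, every maximizer is positive.

For a Wulff shape, $h_W=h_g$ almost everywhere for the surface area measure \cite[Section 7.5]{Sc}. This is the identity $h_g(z)=1$. Now replace $g$ by $(1+t\phi)g$, where $\phi$ is bounded and $\int\phi g=0$. By Aleksandrov's variational lemma \cite[Lemma 7.5.3]{Sc}, the derivative of $\log\vol(M_pg)$ is $\int\phi g\psi_m$. That of the entropy is $-\int\phi g\log g$. Hence $\log g+\psi_m$ is constant.
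\end{proof}

We have $|t|^p/p=\int_0^\infty(1-e^{-wt^2/2})\Lambda(dw)$, where $\Lambda(dw)=c_pw^{-1-p/2}dw$ and $c_p=2^{p/2-1}/\Gamma(1-p/2)\in[c,C]$. Let $(w_i,z_i)$ be a Poisson process with intensity $\Lambda\otimes m$ and law $\PP_0$, and let $A=\sum_iw_iz_i\otimes z_i$. Then
\begin{equation}\label{mix}
e^{-\psi_m(y)}=\E_0\,e^{-\ip{Ay}y/2}.
\end{equation}
Multiplying $m$ by $t$ multiplies $A$ by $t^{2/p}$ in law.

\begin{lem}\label{ind}
If $Y$ has a maximizing density, $W$ is its moment body and $|u|=1$, then
\[
\frac{Q_n}{Q_{n-1}}\le e^{H(Y_u)}\,\frac{\vol_{n-1}(W\cap u^\perp)}{\vol W}.
\]
Consequently $Q_n\le n!\,b_1^n$.
\end{lem}

\begin{proof}
Let $g$ be the density. Apply Lemma \ref{max}(a) in $u^\perp$ to the projection of $\{h_g\le1\}$, whose polar in $u^\perp$ is $W\cap u^\perp$. We obtain $m'$ of mass $n-1$ with $M_pg_{m'}\subset W\cap u^\perp$. Lift $m'$ to a measure $\hat m$ on $\{h_g\le1\}$. By \eqref{mix}, $\int_{u^\perp+tu}e^{-\psi_{\hat m}}$ is largest at $t=0$, because this is true for each $e^{-\ip{Ay}y/2}$. Jensen's inequality on each slice, as in \eqref{gibbs}, yields
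\[
H(Y)-H(Y_u)\le\E\psi_{\hat m}(Y)+\log\int_{u^\perp}e^{-\psi_{m'}}\le H(g_{m'})\le\log\big(Q_{n-1}\vol_{n-1}(W\cap u^\perp)\big).
\]
This is the first claim. For the second, choose $u$ with $h_W(u)=h_g(u)$, and use $e^{H(Y_u)}\le2b_1h_g(u)$ and $\vol W\ge\frac2nh_W(u)\vol_{n-1}(W\cap u^\perp)$.
\end{proof}

For the rest of this section fix a maximizer $g=g_m$, and write $h=h_g$, $\psi=\psi_m$. Integrating \eqref{mix} shows that $\E_0\det A^{-1/2}<\infty$. Let $\PP$ be the probability proportional to $\det A^{-1/2}\PP_0$, and set
\[
\Sigma=A^{-1},\qquad\sigma_u=\ip{\Sigma u}u^{1/2},\qquad\sigma_{z|u}=\min_{t\in\R}\sigma_{z-tu},\qquad\bar A=\gamma_p\int\sigma_z^{p-2}z\otimes z\,dm .
\]
If $\xi$ is an independent standard Gaussian vector, then $Y=\Sigma^{1/2}\xi$ has density $g$. In particular $h(u)^p=\gamma_p\E\sigma_u^p$, and $\Sigma$ has moments of all orders. Mecke's formula \cite[Theorem 4.1]{LP} becomes, for $F\ge0$,
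\begin{equation}\label{mecke}
\E\sum_iF(w_i,z_i,A-w_iz_i\otimes z_i)=\E\iint\frac{F(w,z,A)}{\sqrt{1+w\sigma_z^2}}\,\Lambda(dw)\,dm(z).
\end{equation}
For $\Sigma_w=(A+wz\otimes z)^{-1}$ we have
\begin{equation}\label{rank}
\Sigma_wz=\frac{\Sigma z}{1+w\sigma_z^2},\qquad\ip{\Sigma_wu}u=\sigma_u^2\,\frac{1+w\sigma_{z|u}^2}{1+w\sigma_z^2}.
\end{equation}
In the next lemma, functions of $A$ are continuous on the positive definite matrices. Monotonicity always refers to the order of quadratic forms.

\begin{lem}\label{fkg}
\emph{(a)} Let $B\ge0$. Under the probability proportional to $\det(A+B)^{-1/2}\PP_0$, square integrable increasing functions of $A$ have nonnegative covariance.

\emph{(b)} Let $\eta=(\eta_z)$ be a bounded increasing function of $A$ with values in $L^2(m)$. Let $T$ be a bounded operator from $L^2(m)$ to a Euclidean space, with $|Ta|^2\le\alpha(\int a\,dm)^2+\beta\int a^2dm$ for all $a\ge0$. Then
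\[
\E|T(\eta-\E\eta)|^2\le\alpha\Var\int\eta_z\,dm+\beta\int\Var\eta_z\,dm .
\]

\emph{(c)} If $F$ is bounded and increasing, and $F(A+v\otimes v)\le F(A)+1$ for all $A$ and $v$, then $\E e^{ptF(e^{-2t}A)}\le e^{pt\,\E F(A)}$ for $t\ge0$.
\end{lem}

\begin{proof}
By truncation, all functions may be taken bounded. By monotone convergence we may use the bounded weight $\det(A+B+\epsilon I)^{-1/2}$ and let $\epsilon\to0$ at the end, with $B=0$ in (b) and (c). Discretizing the intensity, we approximate $A$ in law by $\epsilon'I+\sum_{i\le l}N_iv_i\otimes v_i$, with independent Poisson variables $N_i$. The mixed second derivatives of $\log\det(A+B+\epsilon I)$ in $N_i,N_j$ equal $-\ip{(A+B+\epsilon I)^{-1}v_i}{v_j}^2\le0$. So the weighted law of $(N_i)$ is log-supermodular, and (a) is the FKG inequality \cite{FKG}.

The same inequality, applied to conditional laws, shows that $\E[\eta\mid N_1,\dots,N_j]$ increases with $N_j$. Given $N_1,\dots,N_{j-1}$, take two independent copies of $N_j$. Let $a_j\ge0$ be the difference of this conditional expectation at the larger and the smaller copy. Orthogonality of martingale differences gives $\E|T(\eta-\E\eta)|^2=\frac12\sum_j\E|Ta_j|^2$. The same identity holds with $T$ replaced by integration or by the identity of $L^2(m)$. This proves (b).

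For (c), let $N=\sum N_i$, and let $\E'$ refer to the law further weighted by $e^{-ptN}$. This multiplies the intensity by $e^{-pt}$, so in the limit it gives the law of $e^{-2t}A$ under $\PP$. Both $F$ and $N-F$ increase with the $N_i$. Hence
\[
\E'e^{ptF}\le\frac{\E'e^{ptN}}{\E'e^{pt(N-F)}}=\frac1{\E e^{-ptF}}\le e^{pt\,\E F}.\qedhere
\]
\end{proof}

\begin{lem}\label{var}
Let $\chi_z(s)$ be bounded and $C^1$ in $s>0$, with $\chi_z(s)$ and $\chi_z'(s)$ jointly continuous and $0\le-s\chi_z'(s)\le b\min(1,s^p)$. Then
\[
\Var\int\chi_z(\sigma_z)\,dm\le\frac{Cb^2}p\,\E\,m\{z:\chi_z'(\sigma_z)\ne0\}.
\]
\end{lem}

\begin{proof}
The functions $F=-\int\chi_z(\sigma_z)dm$ and $\frac bp\int\sigma_z^pdm-F$ both decrease with $A$. Since $\E[\psi(Y)\mid A]=\frac{\gamma_p}p\int\sigma_z^pdm$, Lemma \ref{fkg}(a) gives $\Var F\le\frac b{\gamma_p}\Cov(F,\psi(Y))$.

Under $\PP_0$, add to $A$ an independent matrix $A'$ built from $tm$. The sum has the law of $(1+t)^{2/p}A$, and $F(A+A')\le F(A)$. By \eqref{mix}, averaging $\det(A+A')^{-1/2}$ over $A'$ gives $\det A^{-1/2}\,\E[e^{-t\psi(Y)}\mid A]$. Therefore
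\[
\E F((1+t)^{2/p}A)\le\E[Fe^{-t\psi(Y)}]/\E e^{-t\psi(Y)} .
\]
Differentiating at $t=0$ gives $\Cov(F,\psi(Y))\le\frac1p\E\int|\sigma_z\chi_z'(\sigma_z)|\,dm$.
\end{proof}

\begin{lem}\label{median}
Let $h(u)=1$. Then $\varphi(t)=\log\E(1+e^t\sigma_u^2)^{-1/2}$ is concave and $\varphi(0)\ge-1$. In particular $\PP(\sigma_u\le6)\ge1/5$.
\end{lem}

\begin{proof}
Put $U=e^tY_u^2/2$, so that $\varphi(t)=\log\E e^{-U}$. Let the subscript $t$ refer to the law weighted by $e^{-U}$. Under it, $A$ has the law in Lemma \ref{fkg}(a) with $B=e^tu\otimes u$, and given $A$ the vector $Y$ is Gaussian with covariance $(A+B)^{-1}$. For a centered Gaussian vector, $Y_u^2$ and $|Y_z|^p$ have nonnegative covariance. Their conditional means decrease with $A$. So $\Cov_t(U,\psi)\ge0$. Integration by parts along the field $y$ gives $\Cov_t(U,2U+p\psi)=2\E_tU$. Hence $\varphi''=\Var_tU-\E_tU\le0$.

Let $\mathcal E$ be an independent standard exponential variable and $V=\log(2\mathcal E/Y_u^2)$. Then $\PP(V>t)=e^{\varphi(t)}$, so $\E\varphi(V)=-1$. Also $\E V=\log2-\gamma-2\E\log|Y_u|\ge0$. Thus $\varphi(0)\ge\varphi(\E V)\ge-1$. Finally, $\PP(\sigma_u\le6)\ge e^{-1}-37^{-1/2}\ge1/5$.
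\end{proof}

\begin{lem}\label{bal}
Let $j\in(0,1]\cup\mathbb N$, let $\Psi\ge0$ be increasing in $A$, and let $u\neq0$. Then
\[
\E\,\Psi\tr(\Sigma^{j+1}\bar A)\le C(1+j)\,\E\,\Psi\tr\Sigma^j,\qquad \E\,\sigma_u^{-2}\ip{\bar A\Sigma u}{\Sigma u}\le C .
\]
\end{lem}

\begin{proof}
We claim that $\ip{\Sigma_w^{j+1}z}z\ge(1+w\sigma_z^2)^{-j-2}\ip{\Sigma^{j+1}z}z$. For $j\le1$ this follows from \eqref{rank} and $\Sigma_w^{j-1}\ge\Sigma^{j-1}$. For integer $j$ it follows by integrating
\[
-\partial_w\ip{\Sigma_w^{j+1}z}z=\sum_{i=1}^{j+1}\ip{\Sigma_w^iz}z\ip{\Sigma_w^{j+2-i}z}z\le(j+1)\ip{\Sigma_wz}z\ip{\Sigma_w^{j+1}z}z,
\]
where we used the log-convexity of moments. Now apply \eqref{mecke} to the identities
\[
\Psi\tr\Sigma^j=\Psi\sum_iw_i\ip{\Sigma^{j+1}z_i}{z_i},\qquad1=\sigma_u^{-2}\sum_iw_i\ip{\Sigma u}{z_i}^2,
\]
and use \eqref{rank} and $\int w(1+w\sigma^2)^{-j-5/2}\Lambda(dw)\ge c\,\sigma^{p-2}/(1+j)$.
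\end{proof}

\section{Proofs of the main results}

We prove Theorem \ref{ent} in two regimes, which together give the numbers $p_n$. In each it suffices to show that every maximizer is ellipsoidal.

\subsection{Case of large $n$}

\begin{prop}\label{key}
There are absolute constants $D$ and $n_0$ with the following property. If $n\ge n_0$, $np\ge(\log n)^D$ and $Q_n\ge\frac12\sqrt n\,Q_{n-1}$, then every maximizer in dimension $n$ is ellipsoidal.
\end{prop}

\begin{proof}[Proof of Theorem \ref{ent} for large $n$ and $np\ge(\log n)^{D+2}$]
Let $d_0=\lceil n/\log^2n\rceil$. The first two hypotheses of the proposition hold in every dimension in $[d_0,n]$. Let $d$ be the largest integer in $(d_0,n]$ with $Q_d\ge\frac12\sqrt d\,Q_{d-1}$, or $d=d_0$ if there is none. Then
\[
b_n\le Q_n\le(\sqrt n/2)^{n-d}Q_d .
\]
By Lemma \ref{ind}, $\log Q_{d_0}=O(n/\log n)$. Since $b_n\ge n^{n/2}$, this excludes $d=d_0$. So $Q_d=b_d$ by the proposition, and \eqref{bn} forces $d=n$. The proposition therefore applies in dimension $n$.
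\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
If the proposition is false, there is a sequence of non-ellipsoidal maximizers with $n\to\infty$, $Q_n\ge\frac12\sqrt nQ_{n-1}$, and $np$ growing faster than every power of $\log n$. We work far along this sequence. We write $a\lesssim b$ if $a\le(\log n)^{O(1)}b$. The letter $\delta$ denotes any quantity that tends to $0$ faster than every power of $1/\log n$, such as $(np)^{-1/10}$. Both conventions may depend on the order of a fixed moment.

Normalize $W=M_pg$ to have covariance $I/n$. We have $h(u)\ge x_u$ for all $u$, and $h(z)=\ip xz=1$. Lemma \ref{ind} and \eqref{hens} give $H(Y_u)\ge-C$ for unit $u$. Put $\ell=\log|Y_u|$. Then $H(Y_u)=\log2+\E\ell+H(\ell)$ and $H(\ell)\le\log(2e\,\E|\ell-\E\ell|)$. Therefore
\begin{equation}\label{spread}
c\le e^{\E\ell}\big(\E\ell_++(\E\ell)_-\big)\le h(u)\,\E\ell_++\sqrt{h(u)}\qquad(|u|=1).
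\end{equation}
Steps 1--4 derive a priori bounds from \eqref{spread}. Step 5 shows that $h$ is close to a Euclidean norm in $C^2$, and Step 6 shows that it equals one.

\medskip\noindent\textbf{Step 1: upper bounds.} \emph{For unit $u$ and fixed $q$,}
\begin{equation}\label{s1}
c\le h(u)\le C,\qquad\E|\log\sigma_u|\le C,\qquad\E\|\Sigma\|^q\lesssim1 .
\end{equation}

Let $\kappa=\min_{|u|=1}h(u)$. The normalization gives $n^{-1/2}\le\kappa\le2$, and $|z|\le1/\kappa$. Put $Ta=\int a\,z\otimes x\,dm$, so that $T1=I$. By \eqref{pao}, for each unit $v$ we have $|x_v|\le C\log n/\sqrt n$ outside a set of $\bar m$-measure $n^{-20}$. So for $a\ge0$, Cauchy--Schwarz gives
\[
|Ta|^2\le\int a|z|^2dm\ \sup_{|v|=1}\int a\,x_v^2\,dm\le\frac{C\log^2n}{\kappa^2n}\Big(\int a\,dm\Big)^2+\frac1n\int a^2dm .
\]
Let $\Delta=\kappa^{-1}(np)^{-1/4}$ and $\tau\ge36$. Choose a smooth nonincreasing $\chi$ with $\chi(s)=1$ for $s^2\le\tau$, $\chi(s)=0$ for $s^2\ge e^\Delta\tau$, and $|s\chi'(s)|\le C/\Delta$. By Lemma \ref{median}, $\eta_z=\chi(\sigma_z)/\E\chi(\sigma_z)\le5$. Lemmas \ref{fkg}(b) and \ref{var} give, uniformly in $\tau$,
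\[
\E|T\eta-I|^2\le C\Big(\frac{\log^2n}{\kappa^2\Delta^2np}+\frac1n\Big)\E\,m\{\sigma_z^2\ge\tau\}=\delta\,\E\,m\{\sigma_z^2\ge\tau\}.
\]
For $L>1$, let $\Pi$ be the spectral projection of $\Sigma$ for $(L\tau,\infty)$. Since $\int x\otimes x\,dm\le2I$,
\begin{equation}\label{count}
\tr\Pi\le2|T\eta-I|^2+2|\Pi T\eta|^2\le2|T\eta-I|^2+Ce^\Delta\tau\tr(\Pi\bar A).
\end{equation}
Put $t_j=\E\tr\Sigma^j$, with $j$ as in Lemma \ref{bal}. That lemma and $\sigma_z^{2j+2}\le|z|^{2j}\ip{\Sigma^{j+1}z}z$ give
\begin{equation}\label{avg}
\E\int_{\{\sigma_z\ge1\}}\sigma_z^{2j}\,dm\le C(1+j)\kappa^{-2j}t_j .
\end{equation}
Integrate \eqref{count} against $d(L\tau)^j$ over $\tau\ge36$, noting that $\int\tau\Pi\,d(L\tau)^j\le\Sigma^{j+1}/L$. Taking expectations and using \eqref{avg} and Lemma \ref{bal}, we obtain
\[
t_j\le n(36L)^j+C_0(1+j)\big(\delta\,(L/\kappa^2)^j+e^\Delta/L\big)\,t_j
\]
with $C_0$ absolute. Take $L=4C_0(1+j)e^\Delta$. We use this inequality twice.

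First let $j=1/(\Delta+\log n)$. Then $(L/\kappa^2)^j\le C$, so $t_j\le Cn$ and $\E\ell_+\le C(\Delta+\log n)\log n$ for all unit $u$. Since $\kappa\Delta\log n\to0$, inequality \eqref{spread} at a minimum point of $h$ gives $\kappa\ge c/\log^2n$. In particular $\Delta\le1$.

Now let $j$ be any fixed positive integer. Then $\delta(L/\kappa^2)^j\to0$, so $t_j\le C_jn$. By \eqref{avg}, the variable $\bar s=\int\sigma_z^{2-p}d\bar m$ satisfies $\E\bar s^j\le C_j\kappa^{-2j}$. By \eqref{hens} and Cauchy--Schwarz, $\bar A\ge(c/\bar s)I$. The second part of Lemma \ref{bal} then gives $\E[\sigma_u^2/\bar s]\le C$, and hence $\E\sigma_u\le C/\kappa$. So $\E\ell_+\le C+\log(1/\kappa)$, and \eqref{spread} gives $\kappa\ge c$. It follows that $\E\sigma_u\le C$ and $h(u)\le C$. By \eqref{spread} again, $\E\ell\ge-C$, so $\E|\log\sigma_u|\le C$.

Finally, let $j=\lceil\log n\rceil$ and $N=(\tr\Sigma^j)^{1/j}\ge\|\Sigma\|$. Then $\tr\Sigma^{j+1}\ge N^{j+1}/e$. Lemma \ref{bal} with $\Psi=N^{q-j}$ gives $\E[N^{q+1}/\bar s]\le Cj\,\E N^q$. By H\"older's inequality, $\E N^q\le(Cj)^q\E\bar s^q\lesssim1$.

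\medskip\noindent\textbf{Step 2: most eigenvalues of $\Sigma$ are bounded below.} By \eqref{s1}, $c\le|x|,|z|\le C$. For any subspace $E$, it follows that $1=\ip xz\le C|P_Ex|+C\dist(z,E)$. By \eqref{pao}, there are absolute constants $\theta\in(0,\frac14)$ and $c_0\in(0,1)$ such that
\begin{equation}\label{weak}
\bar m\{\dist(z,E)\le c_0\}\le e^{-c\sqrt n}\qquad\text{whenever }\dim E\le k:=\lceil\theta n\rceil .
\end{equation}

For $h(z)=1$, the function $\varphi$ of Lemma \ref{median} satisfies $\varphi(C)\le-2$, by \eqref{s1}. Its concavity and $\varphi(0)\geq-1$ give $\E(1+w\sigma_z^2)^{-1/2}\le\min(1,Cw^{-c})$. Let $F(A)=\tr\min(\epsilon A,I)$. By interlacing, adding $v\otimes v$ raises $F$ by at most $\min(1,\epsilon|v|^2)$. So \eqref{mecke} yields
\[
\E F\le Cn\int\min(1,\epsilon w)\min(1,w^{-c})\,\Lambda(dw)\le k/2
\]
for a small absolute $\epsilon$. Let $\mu^2$ be the $k$-th smallest eigenvalue of $\Sigma$. If $\mu\le\sqrt\epsilon\,e^{-t}$, then $F(e^{-2t}A)\ge k$. By Lemma \ref{fkg}(c),
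\begin{equation}\label{bulk}
\PP(\mu\le\sqrt\epsilon\,s)\le s^{cnp}\qquad(0<s\le1).
\end{equation}
If $E$ is spanned by $u$ and the first $k-1$ eigenvectors of $\Sigma$, then
\begin{equation}\label{dist}
\sigma_z\ge\sigma_{z|u}\ge\mu\dist(z,E).
\end{equation}
In particular, for some absolute $c_1>0$, the event $\{\sigma_z<c_1\}$ has $\PP\otimes\bar m$-measure at most $e^{-c\min(np,\sqrt n)}$.

\medskip\noindent\textbf{Step 3: the normals are spread out.} \emph{For some $q\ge\log n$,}
\begin{equation}\label{s3}
\max_{|v|=1}\|z_v\|_{L^q(\bar m)}\lesssim n^{-1/2}.
\end{equation}

Let $q$ be even, let $\beta$ be this maximum, and let $v$ attain it. By \eqref{hens}, $\beta\ge c/\sqrt n$. The second order condition at $v$ is
\begin{equation}\label{second}
(q-1)\int z_v^{q-2}z_{v'}^2\,d\bar m\le\beta^q|v'|^2\qquad(v'\perp v).
\end{equation}
Let $z'=z-tz_vv$, with $t>0$ a small absolute constant. From $h(z')\ge1-tz_vx_v$ we get
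\[
\frac{\gamma_p}p\,\E(\sigma_{z'}^p-\sigma_z^p)=\frac{h(z')^p-1}p\ge\log h(z')\ge-2t|z_vx_v| .
\]
With $v'=\Sigma v-\sigma_v^2v\perp v$, we have $\sigma_{z'}^2-\sigma_z^2=-(2t-t^2)\sigma_v^2z_v^2-2tz_vz_{v'}$. The concavity of $s^{p/2}$ gives
\[
\frac{\sigma_{z'}^p-\sigma_z^p}p\le-\frac{c\,\sigma_v^2}{1+\|\Sigma\|}z_v^2+C|z_vz_{v'}|+\frac Cp(1+\|\Sigma\|)1_{\{\sigma_z<c_1\}} .
\]
By \eqref{s1} and Jensen's inequality, $\E[\sigma_v^2/(1+\|\Sigma\|)]\gtrsim1$. Multiply by $z_v^{q-2}$ and integrate. Using \eqref{second}, \eqref{pao} and Step 2, we find
\[
\beta^q\lesssim q^{-1/2}\beta^q+q\,n^{-1/2}\beta^{q-1}+C^qn\,e^{-c\min(np,\sqrt n)},
\]
where the implied factor does not depend on $q$. Take $q$ to be about a large fixed power of $\log n$. Then the first and third terms are absorbed by the left side, and \eqref{s3} follows.

\medskip\noindent\textbf{Step 4: negative moments.} \emph{For unit $u$ and fixed $q\geq1$,}
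\begin{equation}\label{s4}
\E\sigma_u^{-q}\lesssim1,\qquad\|\sigma_{z|u}^{-1}\|_{L^q(\bar m)}\le C_q/\mu .
\end{equation}

We use induction on scales. For $\varrho\le\varrho_0=e^{-n^{1/5}}$, let $(S_\varrho)$ be the statement
\[
\bar m\{\dist(z,E)\le s\}\le s^{n^{1/4}}\qquad\text{for all }\varrho\le s\le c_0\text{ and }\dim E\le k .
\]
By \eqref{weak}, $(S_{\varrho_0})$ holds. Assume $(S_\varrho)$. We first show that $\Psi=(\sigma_u^2+\varrho^2)^{-q}$ satisfies $\E\Psi\lesssim1$, uniformly in $\varrho$.

Call a point $(w_i,z_i)$ bad if $w_i>1$ and $\sigma_{z_i|u}<\varrho^2$, the latter computed with that point removed from $A$. By \eqref{mecke}, \eqref{bulk} and \eqref{dist}, the expected number of bad points is at most $\frac{Cn}p(\PP(\mu<\varrho)+\varrho^{n^{1/4}})\le\varrho^{2q}$. Since $1=\sum_iw_i\ip{\Sigma u}{z_i}\ip{z_i}u$,
\[
\E\Psi\le1+\E\sum_{i\text{ not bad}}\Psi\,w_i|\ip{\Sigma u}{z_i}\ip{z_i}u| .
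\]
Apply \eqref{mecke}, and put $d=\min(1,\max(\sigma_{z|u},\varrho^2))$. A point that is not bad satisfies $1+w\sigma_{z|u}^2\ge\frac12(1+wd^2)$. By \eqref{rank}, adding it multiplies $\Psi$ by at most $(2(1+\sigma_z^2)/d^2)^q$. Also $\int w(1+wd^2)^{-3/2}\Lambda(dw)\le Cd^{-2}$. Hence
\[
\E\Psi\le1+C_q\,\E\Big[\Psi\,(1+\|\Sigma\|)^q\int|\ip{\Sigma u}z\,z_u|\,d^{-2q-2}dm\Big].
\]
By $(S_\varrho)$, the function $\max(\dist(z,E),\varrho^2)^{-1}$ has bounded $\bar m$-moments of every fixed order. By H\"older's inequality, \eqref{s3} and \eqref{dist}, the inner integral is therefore $\lesssim\sigma_u\|\Sigma\|^{1/2}(1+\mu^{-1})^{2q+2}$. As $\Psi\sigma_u\le\Psi^{1-1/(2q)}$, estimates \eqref{s1} and \eqref{bulk} give $\E\Psi\lesssim1+(\E\Psi)^{1-1/(2q)}$. So $\E\Psi\lesssim1$.

Next we deduce $(S_{\varrho/2})$. For $h(z)=1$ and $|v|\le5\varrho$, concavity gives
\[
h(z+v)^p+h(z-v)^p-2\le2\gamma_p\E\big[(\sigma_z^2+\sigma_v^2)^{p/2}-\sigma_z^p\big]\lesssim\varrho^2 .
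\]
For the last bound use the case $q=2$: the bracket is at most $\sigma_z^{p-2}\sigma_v^2$ on $\{\sigma_z\ge\varrho\}$, and at most $1+\|\Sigma\|$ on the complement, which has probability $\lesssim\varrho^4$. Since $h(z\pm v)\ge1\pm x_v$, it follows that $|h(z+v)^p-1-px_v|\lesssim\varrho^2$. Compare these expansions for two pairs $(x,z)$, $(x',z')$ with $|z-z'|\le4\varrho$, on the ball of radius $\varrho$ about $z'$. We get $|x-x'|\lesssim\varrho/p$, so $|x-x'|\le n^2\varrho$.

Since $cB_2^n\subset W\subset CB_2^n$, the points $x\in\partial W$ in a ball of radius $s$ have $\bar m$-measure at most $(Cs)^{n-1}$. The set $\{|z|\le C,\ \dist(z,E)\le\varrho\}$ is covered by $(C/\varrho)^k$ balls of radius $2\varrho$. So its measure is at most $(C/\varrho)^k(Cn^2\varrho)^{n-1}\le\varrho^{n/2}$. This proves $(S_{\varrho/2})$. Letting $\varrho\to0$ gives \eqref{s4}.

\medskip\noindent\textbf{Step 5: $h$ is almost Euclidean.} By \eqref{hens}, \eqref{s1}, \eqref{s3} and \eqref{s4}, the matrices $\int z\otimes z\,dm$ and $J=\E\bar A$, and their inverses, have norm $\lesssim1$. We claim that
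\begin{equation}\label{conc}
\E|(\bar A-J)v|^2\le\delta\qquad(|v|=1).
\end{equation}
Put $Ta=\int a\,z_vz\,dm$. By \eqref{s3}, $|Ta|\lesssim\frac1n(\int a\,dm+\|a\|_{L^2(m)})$ for $a\ge0$. Let $\tau=(np)^{-1/10}$ and $\eta_z=(\sigma_z^2+\tau^2)^{p/2-1}$. Lemma \ref{var} applies with $b=2\tau^{-4}$, so Lemma \ref{fkg}(b) gives $\E|T(\eta-\E\eta)|^2\lesssim\tau^{-8}/(np)$. Also $0\le\sigma_z^{p-2}-\eta_z\le\tau^2\sigma_z^{p-4}$, so $\E|T(\sigma^{p-2}-\eta)|^2\lesssim\tau^4$ by \eqref{s4}. This proves \eqref{conc}.

Write $s^{[p-1]}=|s|^{p-2}s$, so that $\partial_v\psi(y)=\int y_z^{[p-1]}z_v\,dm$. Gaussian regression on $Y_z$ gives
\begin{align*}
\E[Y_z^{[p-1]}Y_u\mid A]&=\gamma_p\sigma_z^{p-2}\ip{\Sigma u}z,\\
\E[Y_z^{[p-1]}Y_u^3\mid A]&=3\gamma_p\sigma_u^2\sigma_z^{p-2}\ip{\Sigma u}z-(2-p)\gamma_p\sigma_z^{p-4}\ip{\Sigma u}z^3 .
\end{align*}
Insert these in the identities $\E[\partial_v\psi(Y)\,Y_u]=\ip uv$ and $\E[\partial_v\psi(Y)\,Y_u^3]=3\ip uv\E\sigma_u^2$, with $|u|=1$ and $v=J^{-1}u$. The term containing $\ip{\Sigma u}z^3$ contributes $\lesssim1/n$, by \eqref{s1}, \eqref{s3} and \eqref{s4}. By \eqref{conc},
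\[
\E\sigma_u^2=\ip{J^{-1}u}u+O(\delta),\qquad\E\sigma_u^4=\ip{J^{-1}u}u\,\E\sigma_u^2+O(\delta).
\]
So $\sigma_u^2-\ip{J^{-1}u}u$ is $O(\delta)$ in $L^2(\PP)$, and by interpolation in every fixed $L^q(\PP)$. The quantity $(\E\sigma_u^p)^{1/p}$ lies between $1/\E\sigma_u^{-1}$ and $\E\sigma_u$. Hence $\ip{J^{-1}u}u^{1/2}=s_ph(u)+O(\delta)$, where $s_p=\gamma_p^{-1/p}\in[1,2]$.

We now change coordinates so that
\begin{equation}\label{iso}
\int z\otimes z\,dm=I .
\end{equation}
The map and its inverse have norm $\lesssim1$, so the moment bounds above persist up to such factors, with the same variable $\mu$. On $\{h=1\}$ we have $\gamma_p\E\sigma_z^{p-2}=s_p^{-2}+O(\delta)$. So $J=s_p^{-2}I+O(\delta)$, and polarization gives
\begin{equation}\label{s5}
\|\ip{(\Sigma-s_p^2I)u}v\|_{L^q(\PP)}\le\delta\qquad(|u|=|v|=1).
\end{equation}
By \eqref{s4}, $h$ is $C^2$ away from the origin, with
\[
\nabla(h^p/p)=\gamma_p\E\,\sigma_u^{p-2}\Sigma u,\qquad\nabla^2(h^p/p)=\gamma_p\E\big[\sigma_u^{p-2}\Sigma+(p-2)\sigma_u^{p-4}\Sigma u\otimes\Sigma u\big].
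\]
On the sphere these are within $\delta$ of the derivatives of $|u|^p/p$, by \eqref{s5}. Thus $\Phi=h^2/2$ satisfies $\|\nabla^2\Phi-I\|\le\delta$. In particular $h$ is convex, $h=h_W$, $x=\nabla h(z)$ and $|x-z|\le\delta$.

Let $X$ have density proportional to $e^{-\Phi^*}$, where $\Phi^*=\|\cdot\|_W^2/2$. Then $\zeta=\nabla\Phi^*(X)$ has the law of $|\xi|z$, with $z\sim\bar m$ independent of $\xi$. Since $\frac12I\le\nabla^2\Phi^*\le2I$, the Brascamp--Lieb variance inequality gives a Poincar\'e inequality for $X$, and hence for $\zeta$, with an absolute constant. Write $\|\cdot\|_m$ for the norm of $L^2(m)$. For $C^1$ functions $a$ that are homogeneous of a degree in $[-2,2]$, we obtain
\begin{equation}\label{poin}
\Big\|a-\int a\,d\bar m\Big\|_m\le Cn^{-1/2}\|\nabla a\|_m .
\end{equation}

\medskip\noindent\textbf{Step 6: $h$ is Euclidean.} For a vector field $V\in L^2(m)$ put
\[
F_V=\int Y_z^{[p-1]}\ip Y{V(z)}\,dm,\qquad S_V=\frac12\int(V\otimes z+z\otimes V)\,dm .
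\]
By \eqref{iso}, $|S_V|\le|\int V\otimes z\,dm|\le\|V\|_m$. Call $V$ tangent if $\ip Vx=0$. We first prove that
\begin{equation}\label{tan}
(\Var F_V)^{1/2}\le C|S_V|+\delta\|V\|_m\qquad\text{for tangent }V.
\end{equation}

Let $\hat z=\Sigma^{1/2}z/\sigma_z$. The coefficients of $|s|^p/p$ in the normalized even Hermite polynomials are $\alpha_0=\gamma_p/p$ and, for $j\ge1$, $\alpha_j=\gamma_p\prod_{i=1}^{j-1}(p-2i)/\sqrt{(2j)!}$. So $\alpha_j^2\le Cj^{-3/2}$ for $j\geq1$. Given $A$, the Hermite expansion of $F_V$ in $\xi$ has coefficient tensors $\alpha_jI_j$, where
\begin{equation}\label{herm}
I_j=\int\partial_V\big(\sigma_z^p\,\hat z^{\otimes2j}\big)\,dm,\qquad\E[F_V^2\mid A]=\sum_{j\ge0}\alpha_j^2|I_j|^2 .
\end{equation}
Suppose for the moment that $S_V=0$, with $V$ not necessarily tangent. Then we may subtract a constant from $\sigma_z^{p-2}$ in $\alpha_0I_0=\gamma_p\int\sigma_z^{p-2}\ip{\Sigma z}Vdm$, and likewise in $I_1$. Using \eqref{poin} and \eqref{iso},
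\begin{align*}
|\alpha_0I_0|&\le C\|\Sigma\|^{1/2}\|\sigma_z^{p-3}\|_{L^2(\bar m)}\|\ip{\Sigma z}V\|_m,\\
|I_1|&\le C\|\Sigma\|\big(\|(\sigma_z^{p-2}-s_p^{p-2})V\|_m+\|\sigma_z^{p-4}\ip{\Sigma z}V\|_m\big).
\end{align*}
For $j\ge2$, the integrand of $I_j$ is the symmetrization of $U_j\otimes\hat z^{\otimes(2j-1)}$ for a vector $U_j$ with $|U_j|\le2j\sigma_z^{p-1}\|\Sigma\|^{1/2}|V|$. With $\rho=|\ip{\hat z}{\hat z'}|$, this gives $|I_j|^2\le\iint|U_j(z)|^2\rho^{2j-1}dm(z')dm(z)$. Therefore
\[
\sum_{j\ge2}\alpha_j^2|I_j|^2\le C\|\Sigma\|\int\sigma_z^{2p-2}|V|^2\int\frac{\rho^3}{(1-\rho^2)^{3/2}}\,dm(z')\,dm(z).
\]
Here $\rho/\sqrt{1-\rho^2}=|\ip{\Sigma z}{z'}|/(\sigma_z\sigma_{z'|z})$. So the inner integral is $\lesssim n^{-1/2}\|\Sigma\|^{3/2}\mu^{-3}$, by \eqref{s3} and \eqref{s4}. Take expectations, applying H\"older's inequality for each fixed $z$ with \eqref{s1}, \eqref{bulk}, \eqref{s4} and \eqref{s5}. We obtain
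\begin{equation}\label{null}
\|F_V\|_{L^2(\PP)}\lesssim\delta\|V\|_m+\|\ip Vz\|_m\qquad\text{if }S_V=0 .
\end{equation}

Next consider linear fields. For a matrix $B$ we have $F_{Bz}=\ip{\nabla\psi(Y)}{B^TY}$. Integration by parts gives $\E F_{Bz}=\tr B$ and
\[
\Cov(|Y_u|^p/p,F_{Bz})=\ip{\nabla(h^p/p)(u)}{Bu}=:\Omega_B(u).
\]
The bounds \eqref{s4} allow differentiation in $u$ under the expectation. Hence
\begin{equation}\label{ward}
\Cov(F_V,F_{Bz})=\int\partial_V\Omega_B\,dm .
\end{equation}
For symmetric $S$ this gives $\Var F_{Sz}=\int\ip{\nabla^2(h^p/p)Sz}{Sz}dm+\tr S^2\le C|S|^2$.

Now let $V$ be tangent and $S=S_V$. Then $|\ip Vz|=|\ip V{z-x}|\le\delta|V|$, so $|\tr S|\le\delta\sqrt n\|V\|_m$. By \eqref{poin}, $\|\ip{Sz}z\|_m\le Cn^{-1/2}(|\tr S|+|S|)\le\delta\|V\|_m$. Applying \eqref{null} to $V-Sz$ proves \eqref{tan}.

Finally, let $B$ be antisymmetric. The function $\beta=\Omega_B/h^p$ is homogeneous of degree $0$, and it is the derivative of $\log h$ along the rotations generated by $B$. We show that it vanishes. Note that $\int\beta\,dm=\tr B=0$.

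Let $a$ be $C^1$ and homogeneous of degree $0$, and put $R=(\nabla^2\Phi)^{-1}$. Since the field $X\mapsto BX$ is divergence free,
\[
\E\ip{\nabla a(\zeta)}{RBX}=\E\,a(\zeta)\ip\zeta{BX}=-\E\,(a\,h^2\beta)(\zeta).
\]
Moreover $R\nabla(h^2\beta)(\zeta)=B\zeta-RBX$, $R(z)x=z$ and $\ip{\nabla a(z)}z=0$. Together with $\E|\xi|^2=n$, these identities give
\[
\int\partial_{Bz}(h^pa)\,dm=\int\big(\ip{\nabla a}{R\nabla\beta}-(n-p)\,a\beta\big)\,dm .
\]
By \eqref{poin}, the right side is at most $C\|\nabla a\|_m\|\nabla\beta\|_m$ in absolute value. So it equals $\int\ip{\nabla a}Vdm$ for some field $V$, independent of $a$, with $\|V\|_m\le C\|\nabla\beta\|_m$. Replacing $V$ by $V-\ip Vxz$ makes it tangent, and then
\[
\int\partial_{Bz}(h^pa)\,dm=\int\partial_V(h^pa)\,dm\qquad\text{for all such }a.
\]
Applied to the integrands in \eqref{herm}, this shows that $F_{Bz}=F_V$. Applied to $h^{p-2}z\otimes z$, and using \eqref{iso} and $B^T=-B$, it gives $2S_V=(p-2)\int\beta\,z\otimes z\,dm$. So $|S_V|\le C\|\beta\|_m\le Cn^{-1/2}\|\nabla\beta\|_m$. By \eqref{tan}, $(\Var F_{Bz})^{1/2}\le\delta\|\nabla\beta\|_m$.

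The field $U=\nabla\beta-\ip{\nabla\beta}xz$ is tangent, and $\partial_U\Omega_B=|\nabla\beta|^2$. By \eqref{ward} and \eqref{tan},
\[
\|\nabla\beta\|_m^2=\Cov(F_U,F_{Bz})\le\delta\|\nabla\beta\|_m^2 .
\]
So $\nabla\beta=0$, and $\beta=0$ by \eqref{poin}, on the support of $m$. That support is all of $\{h=1\}$, because $x\mapsto z$ is a homeomorphism. As $B$ was arbitrary, $h$ is rotation invariant. Then $W$ is a ball and $g=g_m$ is ellipsoidal, a contradiction.
\end{proof}

\subsection{Case of $p$ close to $1$}

\begin{proof}[Proof of Theorem \ref{ent} for fixed $n\ge2$ and $p$ near $1$]
Suppose that there are non-ellipsoidal maximizers along a sequence $p\uparrow1$. As in the proof of Lemma \ref{max}, write them as $g_m=g_K$, with $m$ isotropic on the sphere and $K=\{\psi_m\le1\}$. By \eqref{link}, $\vol(\Gamma_pK)\le\vol K$. On the sphere, the functions $\psi_m$ are bounded below and bounded in $C^{0,3/4}$. A subsequence converges in $C^{0,1/2}$ to a norm. Its unit ball is an ellipsoid, by the equality case of the centroid inequality for $p=1$ \cite{Pe}. We may assume that it is $B_2^n$.

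The positive definite matrices $T$ of determinant $1$ minimizing $\int_K|Ty|^pdy$ tend to $I$, the only minimizer in the limit. Replacing $K$ by a dilate of $TK$, we get $\rho_K^{n+p}=1+\phi$. Here $\phi\neq0$ is even, has no spherical harmonics of degree $0$ or $2$, and tends to $0$ in $C^{0,1/2}$.

Let $\mathcal C\phi(u)=a_n^p\int|\theta_u|^p\phi(\theta)d\theta$, with $d\theta$ the uniform probability on the sphere. For $3/4\le p<1$ we have $\|\mathcal C\phi\|_{C^2}\le C_n\|\phi\|_{C^{0,1/2}}$ on the sphere. Indeed, write $\mathcal C\phi(u)=\int|y_u|^p\tilde\phi(y)dy$, where $\tilde\phi$ is $\phi(y/|y|)$ times a smooth radial function supported in an annulus. For unit $u$,
\[
\partial_v^2\mathcal C\phi(u)=p(p-1)\int_\R|t|^{p-2}(k(t)-k(0))\,dt,\qquad k(t)=\int_{y_u=t}y_v^2\,\tilde\phi,
\]
and $k$ is $\frac12$-H\"older with compact support.

So $\ell=\frac1p\log(1+\mathcal C\phi)$ tends to $0$ in $C^2$. Let $W$ be the Wulff shape of $e^\ell$. Since $\log\cos t\le-t^2/2$,
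\[
\log\|\theta\|_W=\max_{|u|=1,\ \theta_u>0}(\log\theta_u-\ell(u))\le-\ell(\theta)+(\tfrac12+o(1))|\nabla\ell(\theta)|^2 .
\]
Jensen's inequality gives $\frac1n\log(\vol W/\omega_n)\ge-\int\log\|\theta\|_Wd\theta$. Expanding $\vol K/\omega_n=\int(1+\phi)^{n/(n+p)}d\theta$, we find
\begin{align*}
\frac2n\log\frac{\vol(\Gamma_pK)}{\vol K}&=\frac2n\log\frac{\vol W}{\omega_n}-\frac{2(n+p)}{np}\log\frac{\vol K}{\omega_n}\\
&\ge\frac{1-o(1)}{n+1}\|\phi\|_2^2-(1+o(1))\big(\|\mathcal C\phi\|_2^2+\|\nabla\mathcal C\phi\|_2^2\big).
\end{align*}
By the Funk--Hecke formula, $\mathcal C$ multiplies harmonics of even degree $l$ by $\mu_l=\prod_{i=0}^{l/2-1}\frac{p-2i}{n+p+2i}$. Since $l|\mu_l|$ decreases for $l\ge4$, so does $(1+l(l+n-2))\mu_l^2$. Its value at $l=4$ tends to
\[
\frac{4n+9}{(n+1)^2(n+3)^2}\le\frac{17}{75}\cdot\frac1{n+1}.
\]
Hence $\vol(\Gamma_pK)>\vol K$ eventually, a contradiction.
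\end{proof}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}
(i) We follow the reduction behind the moment-entropy inequalities of \cite{LYZ2}. Define a star set $K(g)$ by $\rho_{K(g)}(\theta)^{n+p}=(n+p)\int_0^\infty g(t\theta)t^{n+p-1}dt$. Then $g$ and $1_{K(g)}$ give the same integral to every nonnegative $p$-homogeneous function. Both sides of \eqref{ineq} scale alike under $g\mapsto ag(\cdot/t)$. So we may assume that $\|g\|_1=\|g_0\|_1$ and $\vol K(g)=\vol K(g_0)$. By Theorem \ref{geo},
\begin{equation}\label{last}
\vol(M_pg)\ge\vol(M_pg_0)=\omega_nh_{g_0}(e_1)^n .
\end{equation}
Let $L$ be the dilate of $K(g)$ with volume $\omega_n$, and $\tilde g=G_{p,\lambda}(\|\cdot\|_L)$. This function is equimeasurable with $g_0$, and $K(\tilde g)=K(g)$. So $g-\tilde g$ integrates to zero against both $1$ and $\|y\|_L^p$. Both $g$ and $\tilde g$ vanish almost everywhere where $\|y\|_L=\infty$. Elsewhere, convexity gives
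\[
\frac{g^\lambda-\tilde g^\lambda}{\lambda(\lambda-1)}\ge\frac{\tilde g^{\lambda-1}(g-\tilde g)}{\lambda-1}\ge\Big(\frac1{\lambda-1}-\frac{\|y\|_L^p}{|\lambda-1|}\Big)(g-\tilde g).
\]
Integrating, we get $\mathcal N(g)\le\mathcal N(g_0)$, with equality only if $g=\tilde g$. The left side of \eqref{ineq} is $\int h_g(\nabla f)^r\ge\int h_{M_pg}(\nabla f)^r$. So \eqref{sob} and \eqref{last} prove \eqref{ineq}.

For $g=g_0$, inequality \eqref{ineq} is the sharp Euclidean Sobolev inequality, so the constant is optimal. If $f\ne0$, equality forces $g=\tilde g$, forces $L$ to be an ellipsoid, and forces equality in \eqref{sob}. For $r>1$ this gives the stated pairs, and these pairs do give equality. (If $f=0$, both sides vanish for every $g$; this trivial case is excluded from the characterization.)

(ii) Let $L$ be the dilate of $\{\sum|y_i|^p\le1\}$ with volume $\omega_n$, and let $g=G_{p,\lambda}(\|\cdot\|_L)$. Then $\mathcal N(g)=\mathcal N(g_0)$. Put $t=h_g(e_1)/h_{g_0}(e_1)$, so that $\Gamma_pL\subset W:=[-t,t]^n$. The density $g_L$ is a product of one-dimensional maximizers. So the computation giving \eqref{link} also gives
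\[
b_n\frac{\omega_n}{\vol W}=\frac{e^{H(g_L)}}{(2h_{g_L}(e_1))^n}=b_1^n .
\]
If $f$ is a function of $\|x\|_\infty$, its gradient is almost everywhere parallel to a coordinate axis. Hence $h_g(\nabla f)=h_{g_0}(e_1)h_W(\nabla f)$. Since \eqref{sob} is sharp among such $f$, the best constant in \eqref{ineq} is at most $(b_n/b_1^n)^{r/n}C_{n,p,r,\lambda}$. By \eqref{bn}, $b_n<b_1^n$ as soon as $(2\pi/p)^{n-1}>n(2e^\gamma n)^n$, which is the stated range. In that range we also have $\vol(\Gamma_pL)<\vol L$.
\end{proof}

\begin{rmk}
We have not determined the exact threshold. A power of $\log n$ separates the two parts of Theorem \ref{main}, and our argument gives no numerical value of $p_n$ in low dimensions. The comparison between the ball and the cube suggests that the threshold is asymptotic to $\pi e^{-\gamma}/n$.
\end{rmk}

\end{document}
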